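\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\sE}{\mathsf E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}
\title{Plasma echoes, BGK waves and the failure of Landau damping\\ for smooth data in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that nonlinear Landau damping for the Vlasov--Poisson equations on $\T_x\times\R_v$ fails in every Sobolev space. Every Schwartz neighborhood of the Maxwellian contains a positive datum whose electric field converges, faster than any power of time, to a nonzero traveling wave. The same holds near any nonnegative Schwartz background, for both electrostatic and gravitational interactions. A chain of plasma echoes first makes the averaged distribution marginally stable. A wave then forms, and its amplitude decreases to a positive limit in such a way that the filaments left by the echoes are never trapped. The remaining errors are removed by an iteration that uses beams of very fast particles.
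\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
We consider a distribution function $F(t,x,v)\ge0$ on $\T\times\R$, where $\T=\R/2\pi\mathbb Z$, which solves
\begin{equation}\label{VP}
\left\{\begin{array}{l}
\p_tF+v\p_xF+E\p_vF=0,\qquad E=-\p_x\phi,\\[1mm]
-\p_x^2\phi=\zeta(\rho-\bar\rho),\qquad \rho=\int_\R F\,dv,\\[1mm]
F(0,x,v)=f^0(v)+h_{in}(x,v).
\end{array}\right.
\end{equation}
A bar denotes the mean in $x$. The sign is $\zeta=1$ for a plasma and $\zeta=-1$ for gravitating matter. In its weakest form, Landau damping asserts that $E(t)\to0$ whenever $f^0$ is stable and $h_{in}$ is small. We show that this is false if smallness is measured in a Sobolev norm of any order.

\subsection{Background}
\subsubsection{Existing work on Landau damping}
The linear theory goes back to Landau \cite{Landau} and Penrose \cite{Penrose}. Caglioti and Maffei \cite{CM} constructed the first damped nonlinear solutions. Mouhot and Villani \cite{MV} proved damping for all small analytic or nearly analytic perturbations of a stable background. Their theorem was extended to Gevrey classes of order less than $3$ in \cite{BMM,GNR1}, and to Gevrey-3 by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}.

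At low regularity the obstruction is the family of traveling waves of Bernstein, Greene and Kruskal \cite{BGK}. Lin and Zeng \cite{LZ} found such BGK waves in every $H^s$ neighborhood of a homogeneous state when $s<3/2$. They also proved that for $s>3/2$ a small neighborhood of a stable state contains no invariant structure with a nonzero field. Whether the field must decay for small data of higher finite regularity, or of class $C^\infty$, is recorded as open in \cite{GNR1,GNR2}.

\subsubsection{Plasma echoes}
The nonlinear effect that forces Gevrey regularity in the positive results is the plasma echo \cite{GOM}. Bedrossian \cite{B} produced arbitrarily long echo chains from small Sobolev data, and so showed that the linearized decay rates are not uniformly valid. His backgrounds are small, and in the electrostatic case they shrink with the perturbation. Zillinger \cite{Z} analyzed infinite chains for a linearized problem. Grenier, Nguyen and Rodnianski \cite{GNR2} constructed damped nonlinear solutions with infinitely many echoes. Recently Luo \cite{Luo} obtained a global solution near a fixed stable background whose profile diverges in a high Sobolev norm. In each of these works the field either tends to zero or is followed only for a finite time.

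\subsection{Main results}
\begin{theorem}[Failure of Landau damping]\label{thm}
Let $\zeta=\pm1$ and let $f^0\ge0$ be a nonzero Schwartz function. For every $N\in\mathbb N$ and $\varepsilon>0$ there is a mean-zero Schwartz function $h_{in}$ with
\[
f^0+h_{in}>0,\qquad \|\jap v^Nh_{in}\|_{H^N(\T\times\R)}\le\varepsilon,
\]
and there are $c\in\R$ and a smooth $E_\infty\not\equiv0$, such that the solution of \eqref{VP} satisfies
\[
\|E(t,\cdot)-E_\infty(\cdot-ct)\|_{C^m(\T)}\lesssim_m\jap t^{-m}\qquad\text{for all }m\in\mathbb N,\ t\ge0.
\]
Moreover $F(t,x+ct,v)$ converges weakly in $L^1$ to the profile of a BGK wave with speed $c$ and field $E_\infty$.
\end{theorem}

\begin{remark}
The theorem applies to a fixed Maxwellian. Multiplying the solution by a Maxwellian in the remaining velocity variables gives the same conclusion on $\T^d\times\R^d$ for every $d$. By approximation, it also applies to the Lorentzian backgrounds of \cite{B}, in the norms $\|\jap vh\|_{H^N}$ used there.
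\end{remark}

\begin{remark}
There is no conflict with \cite{LZ}. The solution leaves the small $H^s$ neighborhoods considered there, and its weak limit has slopes of order one in a very thin layer of velocities.
\end{remark}

\begin{remark}
The data are finely tuned, and $E_\infty$ is much smaller than $\varepsilon$. We make no claim about generic data or about the stability of the limiting wave. We also do not decide whether the field can persist for small data in a Gevrey class of order greater than $3$.
\end{remark}

Several ingredients come from earlier work. The echo chain is the mechanism of \cite{MV,B,Z}, which we solve backwards from a prescribed outcome. Small waves bifurcate from marginally stable states \cite{HD}, and Lin and Zeng \cite{LZ} reach marginal stability by changing the distribution in a thin layer. Here the dynamics produce that layer. We also use the Riccati argument of Hopf \cite{Hopf}, ponderomotive normal forms \cite{CK}, and a moment hierarchy like Benney's \cite{Benney}. Canceling an error by the quadratic effect of a fast oscillation is Nash's idea \cite{Nash}, and carrying a counterterm through an iteration is Moser's \cite{Moser}. No result from these papers is needed in the proof.

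\subsubsection*{Basic notations and conventions}
We fix an even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We also fix a cutoff $\chi_0$ that vanishes for $t\le-1/2$ and equals $1$ for $t\ge0$. By $\p_x^{-1}u$ we mean the mean-zero primitive of $u-\bar u$. A function is \emph{$B$-smooth of size $M$} if its derivatives of order $m$ are $\lesssim_mMB^m$ for all $m\ge0$. Exponents denoted by $C$ are absolute constants. Implicit constants never depend on the large parameters.

Each of \S\ref{sec:echo} and \S\ref{sec:beams} has one large parameter. A quantity is \emph{negligible} if it is bounded, with as many derivatives as we need, by an arbitrarily high negative power of that parameter. This power is prescribed in advance. For exact solutions and their densities, the word refers to the $L^1$ norm and to the Fourier coefficients. All expansions are finite. Their lengths and the implicit constants depend on the prescribed power, \emph{but the exponents $C$ do not}.

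We often solve an equation $u=u_0+\mathcal N(u)$ \emph{by iteration}. Here $\mathcal N$ is a finite sum of multilinear operators that preserve a class of smooth functions, and it shrinks the size of differences by a fixed power of the large parameter. Finitely many Picard steps then leave a negligible residual. Since the number of steps is finite, a loss of derivatives does no harm.

Three elementary facts are used throughout.
\begin{itemize}
\item[(F1)] Suppose $u(t,x)$ is $B$-smooth of size $M_1$ on a time interval of length at least $1$, and its Fourier coefficients in $x$ are bounded by $M_0\le M_1$. By interpolation, it is $B$-smooth of size $BM_0^{1-\kappa}M_1^\kappa$ for every $\kappa>0$.
\item[(F2)] Suppose the gradient of a vector field is $P$-smooth of size $P$. Suppose also that along an orbit of duration at most $P$, the linearized flow between any two times is bounded by $P$. Then derivatives of order $m\ge1$ of the flow along this orbit, including derivatives in parameters, are $\lesssim P^{C(2m-1)}$. This follows by induction from Duhamel's formula.
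\item[(F3)] For a given field, an approximate solution of the Vlasov equation differs in $L^1$ from the exact solution with the same datum by at most the $L^1_{t,x,v}$ norm of its residual.
\end{itemize}

\section{Outline}\label{sec:outline}
Equation \eqref{VP} is invariant under Galilean transformations and under the scaling
\begin{equation}\label{scale}
(F,\phi)\mapsto\big(\lambda F(\lambda t,x,v/\lambda),\ \lambda^2\phi(\lambda t,x)\big).
\end{equation}
Scaling with $\lambda$ near $1$ adjusts the mass, so we may ignore the mean-zero condition. We approximate $f^0$ by a function $0\le\mu\in C_c^\infty$ that is a positive constant on some interval $[c-3,c+3]$, and we translate $c$ to $0$. It then suffices to find data arbitrarily close to $\mu$.

Let $\delta$ be small, with $1/\delta$ an even integer. We use fixed integer powers of $\delta$,
\[
t_1\ll1,\qquad V=(\delta t_1)^{-1}\ll s_*\ll L,\qquad T=L^{N+10},\qquad\eta=V^{-10}.
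\]
The exponent of $t_1$ is chosen in Lemma \ref{lem:compress}, and those of $s_*$ and $L$ in \S\ref{sec:echo}. Except in \S\ref{sec:echo}, we use the units given by \eqref{scale} with $\lambda=TV$. The final wave then has amplitude one. The solution in Theorem \ref{thm} will start at time $t_{in}=(TV)^{-1}$, but it is convenient to define all fields for $t\ge-1$.

The shape $U$ of the final wave and a real number $D$ are parameters, which are determined only at the end. Let $\mathcal K$ be the set of pairs $(U,D)$ such that
\[
U=\cos x+U_\perp+\text{const},\quad U(0)=0,\quad |D-1|\le c_1,\quad\|U_\perp\|_{C^3}\le c_1,\quad\|U_\perp\|_{C^m}\le\mathfrak b_m\ \ (m\ge4),
\]
where $U_\perp$ is even and orthogonal to $1$ and $\cos x$. The constant $c_1$ is small, and the $\mathfrak b_m$ are absolute constants fixed in the proof of Proposition \ref{prop:end}. All estimates are uniform on $\mathcal K$. The energy $H=v^2/2+U(x)$ has a hyperbolic point at the origin, and $H=0$ on the separatrix.

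Put $t_2=1/10$, and for a large absolute constant $C_*$ let
\[
A_0(t)=\omega(t)\big(1+e^{-\sqrt{t+C_*}}\big).
\]
Here $\omega\ge0$ vanishes for $t\le t_1$ and equals $1$ for $t\ge t_2$. In between we require $|\p_t^m\omega|\lesssim t^{-2-m}$ and $t^2\omega\le1/60$, and also $t^2\omega\ge1/200$ for $t\ge2t_1$. The potential will be close to $A_0U$, apart from an early pulse that contains the echoes.

\medskip\noindent\textbf{Step 1: Phase mixing in a decreasing wave.}
We first study transport by a prescribed potential.

\begin{definition}
A potential $\phi=\phi^e+A_0(t)U+\phi^p+d(t)U$ is \emph{admissible at level} $K\ge V^{20}$ if the following hold.
\begin{itemize}
\item[(A1)] $\phi^e$ is supported in $0<t<1/V$, and its field satisfies
\[
\int t\,\|E^e\|_{C^1_x}\,dt\le\delta^{3/2},\qquad\int\big(\|E^e\|_\infty+t\|\p_tE^e\|_\infty\big)dt\le\delta V.
\]
\item[(A2)] $\phi^e$ and $\phi^p$ are $K$-smooth of size $K$, and $\phi^p$ is supported in $-3/4\le t\le K$. The function $d=\chi_0\sum_id_ie^{-t/\tau_i}$ is a finite sum with $d_i>0$ and $100\le\tau_i\le K$.
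\item[(A3)] The derivatives of order at most $2$ of $\phi^p$ and of $dU$ are bounded by $\eta\jap t^{-3}$.
\item[(A4)] Let $A=A_0+d$. For $t\ge t_2$ there is a smooth family of diffeomorphisms $\Psi_t$, within $\eta$ of the identity in $C^2$ and equal to it for $t\ge K$. It transforms the characteristic vector field into $(v,-AU'(x))+r$, where $\|r(t)\|_{C^1(|v|\le3V)}\le\eta\ddot A(t)$.
\end{itemize}
\end{definition}

We will see that only particles starting in the thin rectangle
\[
\mathcal Q=\{|x-\pi|\le\delta/2,\ |v|\le2V\}
\]
can become trapped. Data that are constant on $\mathcal Q$ therefore mix rapidly.

\begin{proposition}[Mixing]\label{prop:mix}
Let $\phi$ be admissible at level $K$, and let $f$ solve the linear Vlasov equation with this potential. Assume that $f(-1)$ is $K$-smooth of size $K$ and supported in $|v|\le R$, where $R\ge K$. Assume that $f(0)$ is constant on $\mathcal Q$.
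\begin{itemize}
\item[(i)] We have $\|\nabla f(t)\|_{L^1}\lesssim R(K\jap t)^C$.
\item[(ii)] Suppose $f(-1)$ is independent of $x$ for $|v|\ge K$, and let $\tau\ge1$. Then $\int v^if\,dv$ is $(K\tau)^C$-smooth on $[0,\tau]\times\T$, of size $R^{i+1}(K\tau)^C$.
\item[(iii)] As $t\to\infty$, $f(t)$ converges weakly to a steady state of the potential $U$. Its density has the form $\rho_\infty=\mathsf N(U)$, and for an absolute exponent $C_0$,
\begin{equation}\label{mix}
\sup_k|\hat\rho(t,k)-\hat\rho_\infty(k)|\lesssim_mRt^{-m}\qquad(t\ge K^{C_0}).
\end{equation}
Also $\|\mathsf N\|_{C^m[-3,0]}\le C_mV^C\|f\|_{L^1\cap L^\infty}$, where $C_m$ depends only on $m$.
\item[(iv)] Suppose instead that $f(0)=e^{i\ell x}g$ with $\ell\ne0$, where $g$ is $K$-smooth of size $K$, is supported in $|v|\le R$ and vanishes on $\mathcal Q$. Then \eqref{mix} holds with $R|\ell|$ in place of $R$, and
\[
\sup_k|\hat\rho(t,k)|\lesssim_mR\big((K\jap t)^C/|\ell|\big)^m\qquad(t\ge t_2,\ m\ge1).
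\]
For this part $\phi^e$ need only be $K$-smooth in $x$, and $\p_tE^e$ may be a measure in $t$.
\end{itemize}
\end{proposition}

\noindent\textbf{Step 2: An approximate solution generated by echoes.}
For $(\phi,f)$ as above, define the \emph{counterterm} $S$ and the \emph{error} $\sigma$ by
\begin{equation}\label{error}
S=-U''-\zeta(\rho_\infty-\bar\rho),\qquad\sigma=-\p_x^2\phi-\zeta(\rho-\bar\rho)-A_0(t)S(x).
\end{equation}
Thus $\sigma\to0$ as $t\to\infty$. If $\sigma$ and $S$ both vanish, then $f$ solves \eqref{VP}. The absolute exponents $C_2,C_3,C_4$ below are fixed in \S\ref{sec:beams}.

\begin{definition}
A pair $(\phi,f)$ as in Proposition \ref{prop:mix}(ii) is a \emph{configuration of level $K$ and accuracy $p$} if the following hold with $\Lambda=K^{C_2}$.
\begin{itemize}
\item[(C1)] The derivatives of order $m$ of $\phi^e$, $\phi^p$ and $f(-1)$ are bounded by $\mathfrak c_mK^{1+m}$. The sum defining $d$ contains the term $K^{-p-C_4}e^{-t/K}$.
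\item[(C2)] $f(-1)\ge0$ is supported in $|v|\le5\Lambda^{1/2}$ and is at least $K^{-p/8}$ for $|v|\le3\Lambda^{1/2}$. Also $\|f\|_{L^1\cap L^\infty}\le K^3$.
\item[(C3)] $|\hat\sigma(t,k)|\le K^{-p}$ for all $k$ and all $t\ge t_{in}$.
\end{itemize}
It has \emph{margin} $\mathfrak m$ if (A3) and (A4) hold with $\eta-\mathfrak m$ in place of $\eta$, and $f(0)$ is constant on the $\mathfrak m$-neighborhood of $\mathcal Q$.
\end{definition}

\begin{proposition}[Approximate solution]\label{prop:base}
There is a power $K_1$ of $1/\delta$, with exponent depending only on $N$, with the following property. For every large $p$ there are constants $\mathfrak c_m$ such that, for small $\delta$, there is a configuration of level $K_1$, accuracy $p$ and margin $\eta/2$. It depends continuously on $(U,D)\in\mathcal K$, and
\begin{equation}\label{S0}
\sup_k|\hat S(k)-\hat S_0(k)|\le K_1^{-p},\qquad S_0:=-U''-D(U-\bar U).
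\end{equation}
Its datum $f(-1)$ is obtained from \eqref{datum} below by rescaling and free transport.
\end{proposition}

\noindent\textbf{Step 3: Removal of the error.}
The linearized Vlasov--Poisson equations around this solution have violent echo instabilities, and we never invert them. Instead we add particles so fast that their field oscillates too rapidly to affect the others, up to a change of coordinates. At second order these particles carry a slowly varying charge, which we can prescribe.

\begin{proposition}[Correction]\label{prop:step}
There is an absolute $p_0$ such that the following holds for $p\ge p_0$, $p'\in\{p,p+1\}$ and $K\ge K_0(p,(\mathfrak c_m))$. Let $(\phi,f)$ be a configuration of level $K$, accuracy $p$ and margin $\mathfrak m\ge1/K$. Then there is a configuration $(\phi',f')$ of level $K'=K^{C_2C_3}$, accuracy $p'$ and margin $\mathfrak m-1/K$, with the same $\phi^e$ and the same constants $\mathfrak c_m$, such that
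\begin{equation}\label{incr}
e^{t/K'}|\p^m(\phi'-\phi)|+|\p^m(f'-f)(-1)|\le\mathfrak c_mK^{-p/5}(K')^m\qquad\text{for all }m.
\end{equation}
Continuous dependence on $(U,D)$ is preserved.
\end{proposition}

Here continuity refers to the $C^\infty$ topology on bounded time intervals. We take the $\mathfrak c_m$ larger than certain absolute constants determined by $\mathcal K$ and our fixed cutoffs.

\begin{proposition}\label{prop:end}
Propositions \ref{prop:mix}, \ref{prop:base} and \ref{prop:step} imply Theorem \ref{thm}.
\end{proposition}
\begin{proof}
Fix $p=p_1$ large in terms of $N$, and then take $\delta$ small. Iterating Proposition \ref{prop:step} gives configurations $(\phi_j,f_j)$ of levels $K_j$. We raise the accuracy $p_j$ by one whenever the next level is large enough to allow it, so that $p_j\to\infty$. The margin is never exhausted, because $\sum_jK_j^{-1}\ll\eta$.

By \eqref{incr} and (C2), $f_j(-1)$ converges in the Schwartz space to a positive function. Likewise $\phi_j\to\phi$, and $\phi-U$ decays with all its derivatives faster than any power of $t$. Let $f$ be the corresponding solution of the linear Vlasov equation. Proposition \ref{prop:mix}(i) and (F3) give
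\begin{equation}\label{cauchy}
\sup_t\|f_{j+1}(t)-f_j(t)\|_{L^1}\le K_j^{-p/6}.
\end{equation}
Hence $f(t)$ converges weakly to a steady state of the potential $U$, and the counterterms $S_j$ converge to some $S$. By (C3),
\[
-\p_x^2\phi=\zeta(\rho-\bar\rho)+A_0(t)S\qquad(t\ge t_{in}).
\]

We now choose $(U,D)$ so that $S=0$. By Proposition \ref{prop:mix}(iii), $S_0-S=G(U)$ for a function $G$ with $\|G\|_{C^m}\le C_mK_1^C$. By \eqref{S0} and \eqref{cauchy}, the Fourier coefficients of $G(U)$ are at most $K_1^{-p/7}$. Therefore $|G|\lesssim K_1^{C-p/14}$ on the range of $U$. Interpolating with the $C^{2m}$ bound gives $\|G\|_{C^m}\le C_m'\delta$ on that range, with absolute constants $C_m'$.

Write $G(U)=G_1\cos x+G_\perp$, and define
\[
\tilde D=1-G_1,\qquad\tilde U_\perp=(-\p_x^2-D)^{-1}G_\perp.
\]
Then $|\tilde D-1|+\|\tilde U_\perp\|_{C^3}\lesssim\delta$. For $m\ge3$, $\|\tilde U_\perp\|_{C^{m+1}}$ is bounded in terms of $m$ and $\|U\|_{C^m}$ alone. This defines the $\mathfrak b_m$ recursively so that our map sends $\mathcal K$ into itself.

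The set $\mathcal K$ is convex and compact in $C^\infty\times\R$. The map is continuous, because \eqref{mix} and \eqref{cauchy} exhibit each $\hat S(k)$ as a uniform limit of continuous functions of $(U,D)$. The Schauder--Tychonoff theorem gives a fixed point. At that point
\[
S=(1-D)\cos x+(-\p_x^2-D)U_\perp-G(U)=0.
\]
So $f$ solves \eqref{VP} for $t\ge t_{in}$, and its field tends to $-U'\not\equiv0$.

Finally we return to the original units. There the oscillating part of \eqref{datum} has weighted $H^N$ norm $O(L^{N+3}/T)=O(L^{-7})$. This remains true after free transport to $t_{in}$, which is time $1$ in those units. By \eqref{incr}, all other contributions to $f(t_{in})-\mu$ are $O(K_1^{C(N+1)-p/8})$. Both bounds tend to zero with $\delta$.
\end{proof}

\section{Phase mixing in a decreasing wave}\label{sec:mix}
In this section we prove Proposition \ref{prop:mix}. Label a characteristic by its position and velocity $(z,v)$ at time $0$, and let $X(t)\in\R$ be its lifted position. The Jacobi field $\xi=\p_vX$ solves
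\[
\ddot\xi=\p_xE(t,X)\xi,\qquad\xi(0)=0,\quad\dot\xi(0)=1.
\]
A label is \emph{fast} if $|v|\ge V/2$. It is \emph{slow} if $|v|\le V$ and $|z-\pi|\ge\delta/4$ modulo $2\pi$.

\subsection{Characteristics}
\begin{lemma}\label{lem:fast}
For a fast label, $|\dot X-v|\lesssim\delta V$, $\xi\approx t$ and $(\dot X\dot\xi-E\xi)/v\approx1$. The linearized flow between any two times in $[-1,t]$ is $O((K\jap t)^C)$, uniformly in $v$.
\end{lemma}
\begin{proof}
The velocity bound follows from (A1), (A3) and the equation for $\dot X^2/2+A_0U(X)$, since $\int|\dot A_0|\lesssim t_1^{-2}=\delta^2V^2$. For any Jacobi field, $\cW=\dot X\dot\xi-E\xi$ satisfies
\[
\frac d{dt}\frac\xi{\dot X}=\frac{\cW}{\dot X^2},\qquad\dot\cW=-(\p_tE)\xi.
\]
We have $\int t\|\p_tE\|_\infty dt\lesssim\delta V$. For $\xi=\p_vX$, Gronwall's inequality therefore gives $\cW=v(1+O(\delta))$. For the Jacobi field $\p_zX$ it gives $|\cW|\lesssim K^C$. The last assertion follows because the flow preserves area.
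\end{proof}

Let $\delta_0$ be a small absolute constant, to be fixed in the proof of Lemma \ref{lem:exit}.

\begin{lemma}\label{lem:compress}
Let $t_1$ be a sufficiently high power of $\delta$. For all labels, $3/4\le t\dot\xi/\xi\le5/4$ on $(0,t_2]$, and the linearized flow on $[-1,t_2]$ is $O(K^C)$. If $|z-\pi|\ge\delta/4$, then the image at time $t_2$ of the line $\{z\}\times\R$ passes within $2\delta_0$ of the origin of $\T\times\R$.
\end{lemma}
\begin{proof}
By (A1) and (A3), $m=t\dot\xi/\xi$ equals $1+O(\delta)$ for $t\le t_1$. On $[t_1,t_2]$ we have $t\dot m=m-m^2+t^2\p_xE$ and $|t^2\p_xE|\le1/25$, so $m$ stays in $[3/4,5/4]$. On this interval Gronwall's inequality for $(\xi,t\dot\xi)$ loses at most $t_1^{-2}$. This gives the bound on the linearized flow. It also shows that $\phi^p+dU$ moves orbits by $O(\eta V^4)$ up to time $t_2$, so we may omit that term in the last assertion.

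Choose $v$ so that $\dot X(t_2)=0$, and suppose that $X(t_2)$ is at distance at least $\delta_0$ from $2\pi\mathbb Z$. Since $U$ is even, we may assume $X(t_2)\in[\delta_0,\pi]$. In the backward time $r=\log(t_2/t)$, as long as $t\ge t_1$,
\[
X_{rr}+X_r=-t^2A_0U'(X).
\]
On $[\delta_0,\pi]$ we have $c(\pi-x)\le-U'(x)\le2(\pi-x)$. Since $t^2A_0\le1/50$, the region $0\le X_r\le(\pi-X)/2$ is invariant. The quantity $Y=X+X_r=X-t\dot X$ therefore satisfies $Y\le\pi$ and $Y_r\ge0$, and $Y_r\ge c(\pi-Y)$ for $t\ge2t_1$. Hence $|Y(t_1)-\pi|\lesssim t_1^c\le\delta^2$. But $|Y(t_1)-z|\le\delta^{3/2}$ by (A1), which is a contradiction.
\end{proof}

The next lemma is the reason for letting the amplitude decrease. The trapping region shrinks, so a particle that leaves the hyperbolic point never falls back into it.

\begin{lemma}[No trapping]\label{lem:exit}
Each slow label has an exit time $t_e\in[t_2,\infty]$ such that the following hold with $q=e^{-2\sqrt{t_e}}$ and $a=A-1$.
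\begin{itemize}
\item[(a)] For $t\ge t_2$ we have $\xi>0$, $|\dot\xi|\lesssim\xi$ and $|\dot X|\le2V$.
\item[(b)] If $t_2\le t\le t'\le t_e$, then $\xi(t')\gtrsim e^{(t'-t)/3}\xi(t)$. If $t_e\le t\le t'$, then $\xi(t')\gtrsim q\xi(t)$.
\item[(c)] For $t\ge\max(t_e,K)$, the energy $H=H(X,\dot X)$ satisfies
\[
H\ge cq-CK^2a(t),\qquad|\p_vH|\ge\Big(\frac{cq}{Kt}-CKa(t)\Big)\xi.
\]
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Coordinates.} We use the coordinates of (A4). The function $a$ is small, decreasing and log-convex, with $\ddot a\le|\dot a|/100$ and $|\dddot a|\le\ddot a/100$. The origin is hyperbolic with exponents near $\pm1$. The usual contraction argument, in the space with weight $\ddot a$, therefore gives an orbit of size $O(\eta\ddot a(t))$. We translate this orbit to the origin.

Put $ds=\sqrt A\,dt$ with $s=0$ at $t_2$, and put $u=v/\sqrt A$. Let $|Z|$ be the distance from $Z=(x,u)$ to the origin of the cylinder. Then
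\[
x'=u+r_1,\qquad u'=\beta u-U'(x)+r_2,\qquad|r|\lesssim\eta\gamma|Z|,\quad|Dr|\lesssim\eta\gamma,
\]
where $\beta=-\dot A/(2A^{3/2})$ and $\gamma=-\beta'$. Since $\dot a^2\le a\ddot a$, we have $\gamma\approx\ddot a$. Thus $0<\gamma\lesssim\beta$, and $\int\beta\,ds$ is small. Up to constants, $\beta$ and $\gamma$ decrease, and they do so no faster than $e^{-s/50}$.

In this proof $(\xi,\nu)$ denotes $\p_vZ$. Define
\[
\cE=u^2/2+U(x),\qquad\cW=u\nu-(\beta u-U'(x))\xi.
\]
Direct differentiation gives
\begin{equation}\label{EW}
\cE'=\beta u^2+O(\eta\gamma|Z|^2),\qquad\cW'=\beta\cW+\gamma u\xi+O\big(\eta\gamma|Z|(|\xi|+|\nu|)\big).
\end{equation}

\emph{Exit.} We claim that either the orbit stays near the origin forever, or there is a time $s_e$ at which
\begin{equation}\label{exit}
\xi>0,\qquad|u|\gtrsim1,\qquad\cE\gtrsim\gamma,\qquad\operatorname{sgn}(u)\,\cW\gtrsim\gamma|u|\xi.
\end{equation}
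By Lemma \ref{lem:compress}, at $s=0$ our point lies on a graph with slope in $[7,13]$ that passes within $3\delta_0$ of the origin. If $|Z(0)|\ge C\delta_0$, then $|u|\ge4|x|$. In that case $\cE\ge u^2/4$ and $\operatorname{sgn}(u)\cW\ge|u|\xi$, so we take $s_e=0$.

Otherwise let $s_e$ be the first time at which $|Z|=\delta_1$, where $\delta_0\ll\delta_1\ll1$. Before that time the slope $m=\nu/\xi$ solves $m'=1-m^2$ up to a small error. So $m\in[1/2,13]$, which proves the first part of (b).

The sector $\Sigma=\{|u-x|\le|u+x|/2\}$ is forward invariant up to time $s_e$. Outside $\Sigma$, $|u-x|\approx|Z|$ decays at rate at least $1/2$. Inside $\Sigma$, $|u+x|\approx|u|\approx|Z|$ grows at a rate between $1/2$ and $2$, and $u$ has a fixed sign, say positive. If $s_e<\infty$ and $s_1$ is the time of entry into $\Sigma$, it follows that
\[
|Z(s_1)|^2\lesssim\delta_0e^{-s_1/2}\cdot e^{-(s_e-s_1)/2}=\delta_0e^{-s_e/2}.
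\]
In $\Sigma$, \eqref{EW} gives $\cE'\ge\beta u^2/2$ and $\cW'\ge\beta\cW+\gamma u\xi/2$. We integrate from $s_1$, keeping the positive contribution of the last unit of time:
\[
\cE(s_e)\ge c\delta_1^2\beta(s_e)-C\delta_0e^{-s_e/2},\qquad\cW(s_e)\ge\big(c\delta_1\gamma(s_e)-C\delta_0^{1/2}e^{-s_e/4}\big)\xi(s_e).
\]
If $\delta_0$ is small in terms of $\delta_1$ and $C_*$, this proves \eqref{exit}.

\emph{After the exit.} Suppose again that $u>0$. As long as $\cE$, $\cW$ and $\xi$ are positive, we have $|Z|\lesssim u$ and $u|\nu|\lesssim\cW+u\xi$. Then \eqref{EW} shows that $\cE$ and $\cW$ increase, and
\[
(\xi/u)'=(1+O(\eta))\,\cW/u^2+O(\eta\gamma)\,\xi/u.
\]
Hence positivity persists forever, and $\xi/u$ is increasing up to a constant factor. Moreover $\cE+3$ changes only by a factor close to $1$, and $u^2\ge2\cE\gtrsim\gamma(s_e)\gtrsim q$. So $\sup u/\inf u\lesssim q^{-1/2}$, which proves the second part of (b). Integrating the last display also gives $\xi/u\lesssim\jap s\cW/q$.

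In all cases $\xi$ stays positive forever. The slope therefore solves $m'=-(1+O(\eta))m^2+O(1+|m|)$ for all $s\ge0$ without blowing up, and this forces $|m|\lesssim1$. As a result, returning to the original coordinates changes $\xi$ by a factor $1+O(\eta)$. This proves (a) and (b). For $t\ge K$ we have $\Psi_t=\mathrm{id}$, so $H=\cE+O(K^2a)$ and $\p_vH=\cW+O(Ka\xi)$. This proves (c).
\end{proof}

We record some consequences. Since $\xi(t_2)\gtrsim1/V$, part (b) gives $\xi\gtrsim1/V$ for all $t\ge t_2$. On each line of slow labels, $\int\xi\,dv\lesssim Vt$, because $X$ is monotone in $v$. Therefore, among slow labels,
\begin{equation}\label{measure}
|\{\xi(t)\ge M\}|\lesssim Vt/M,\qquad|\{t_e\ge t\}|\lesssim V^2te^{-t/3}.
\end{equation}
Suppose $\xi(t)\le2M$, where $M\ge K$, and put $Q=\exp(C\sqrt{\log M})$. By (b), either $t_e\ge t$, or else $t_e\lesssim\log M$ and $q\ge1/Q$. In both cases
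\begin{equation}\label{Q}
\xi(t'')\gtrsim\xi(t')/Q\qquad(t_2\le t'\le t''\le t).
\end{equation}
Every fixed power of $Q$ is $O(M^\kappa)$ for every $\kappa>0$.

\subsection{Mixing in the limiting potential}
On $\{H>0\}$ put $J=\sqrt{2H}$.

\begin{lemma}\label{lem:steady}
Let $y\mapsto Z(y)$ be a curve in $\{H>0\}$ carrying a measure $n(y)dy$ with $n\in C_c^\infty$. Let $B\ge2$. On the support of $n$, assume that $n$ and $\p_yZ$ are $B$-smooth of size $B$, and that $J\ge1/B$ and $|\p_yJ|\ge1/B$. Transport the measure by the flow of $H$. For $t\ge B^C$, the Fourier coefficients of its density differ from their limits by $O_m(|\operatorname{supp}n|\,t^{-m})$, uniformly in $k$.
\end{lemma}
\begin{proof}
We may assume $v>0$. The period of an orbit is $P(J)=\int_\T(J^2-2U)^{-1/2}dx$. With $\Omega=2\pi/P$, the flow has the form $x=\mathcal X(\vartheta+\Omega(J)t,J)$, where $\mathcal X(\vartheta,J)-\vartheta$ is periodic in $\vartheta$. The explicit integrals show that $\Omega'$ and $\p_\vartheta\mathcal X$ are $\gtrsim B^{-C}$. They also show that the gradients of $\Omega$, $\mathcal X$ and $\vartheta$ are $B^C$-smooth of size $B^C$. These bounds are uniform for $J\ge1/B$.

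Along the curve, the position $x(t,y)$ therefore satisfies $|\p_yx|\gtrsim tB^{-C}$ and $|\p_y^mx|\lesssim(tB^C)^m$. If $|k|\ge t^{1/4}$, each integration by parts in $\int ne^{-ikx}dy$ gains $B^C/|k|$. The same is true at all later times, and hence in the limit. If $|k|\le t^{1/4}$, expand $e^{-ik\mathcal X}$ in a Fourier series in the angle. The zero mode does not depend on $t$. For the mode $l\ne0$, each integration by parts in $y$ gains $B^C\jap k/(|l|t)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mix}}
For $t\le t_2$, parts (i) and (ii) need only Lemma \ref{lem:compress}, (F2) and the argument for time derivatives below. Write $f(0)=c_*\chi(v/V)+g$, where $c_*$ is the value of $f(0)$ on $\mathcal Q$. Then $g$ is $K^C$-smooth and is supported on slow and fast labels.

The gradient of the first term is supported on fast labels. Its evolution is therefore $(K\jap t)^C$-smooth, by Lemma \ref{lem:fast} and (F2). After subtracting the steady state $c_*\chi(H/3)$, it is a superposition of vertical segments in $\{J\ge1\}$, to which Lemma \ref{lem:steady} applies. So all the arguments below cover this term, and we concentrate on $g$.

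\emph{Gradient bound.} Area preservation gives
\[
\p_z(X,\dot X)=\frac{\p_zX}\xi(\xi,\dot\xi)-\Big(0,\frac1\xi\Big),\qquad\frac d{dt}\frac{\p_zX}\xi=-\frac1{\xi^2}.
\]
On slow labels the differential of the flow is therefore $O((K\jap t)^C\xi)$. The differential of the inverse flow has the same norm. Integrating in $v$ proves (i).

\emph{Smoothness in $x$.} For $t\ge t_2$ we use $(y,z)=(X,z)$ as coordinates on the support of $g$, and write $\dot X=u(t,y,z)$. With $\mathsf D=\p_t+u\p_y$ we have
\[
\mathsf Du=E,\qquad\mathsf Dg=0,\qquad\mathsf D\log\xi=\p_yu=O(1).
\]
Let $P=(K\jap t)^C$, and give $\p^\alpha=\p_y^i\p_z^j$ the weight $w=i+2j$. We claim that along an orbit with $\xi(t)\le2M$,
\begin{equation}\label{burgers}
|\p^\alpha u|\lesssim Q^{C_\alpha}P^{2w-3}\quad(w\ge2),\qquad|\p^\alpha g|+|\p^\alpha\log\xi|\lesssim Q^{C_\alpha}P^{2w}\quad(w\ge1).
\end{equation}
These bounds hold at $t_2$. For $w\ge2$, the quantity $\xi^{-i-1}\mathsf D(\xi^{i+1}\p^\alpha u)$ is the sum of $\p^\alpha E$ and products of two derivatives of $u$. In each product the weights lie in $[2,w-1]$ and add up to $w+1$. By induction the products are $O(Q^{C_\alpha}P^{2w-4})$. We integrate in time and use \eqref{Q}, which also holds for fast labels. This proves the bound for $u$. The bounds for $g$ and $\log\xi$ follow in the same way, with integrating factor $\xi^i$.

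Up to normalization, the $k$th Fourier coefficient of the moment of order $i$ is
\[
\iint u^i\,g\,\xi^{-1}e^{-iky}\,dy\,dz.
\]
Insert the cutoff $\chi(\xi/M)$ with $M=(K\jap k\jap t)^{m+1}$. The part removed is bounded by \eqref{measure}. In the remaining part we integrate by parts $m+1$ times in $y$, using \eqref{burgers}. The result is $O(R^{i+1}((K\jap t)^C/|k|)^m)$ for $m\ge1$. This proves the assertion in (ii) for derivatives in $x$. Integrating by parts in $z$ instead, with $\ell$ in place of $k$, proves the second estimate in (iv).

\emph{Smoothness in $t$.} Split $f(-1)$ with the cutoff $\chi(v/K)$. For the part with $|v|\lesssim K$, the Vlasov equation expresses time derivatives of moments through spatial derivatives of moments. The other part starts independent of $x$, on fast labels, and the field vanishes near $t=-1$. Translating this solution in time therefore amounts to translating the field while keeping the datum. We apply (F2) with the translation as a parameter. This completes (ii).

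\emph{Convergence.} Let $t\ge K^{C_0}$ and $t_0=t^\kappa\ge K^2$, where $\kappa$ is a small absolute constant. For $t'\ge t_0$ we have $a(t')\lesssim e^{-\sqrt{t'}}$. By (i) and (F3), replacing the flow after time $t_0$ by the flow of $H$ changes $f$ by $O(Rt^{-m})$ in $L^1$, uniformly in time. By \eqref{measure}, the same is true if we insert $\chi(\xi(t_0)/M)$ with $M=t^{m+1}$.

The remaining slow labels have $t_e\lesssim\log t$ and $q\ge1/Q$. By Lemma \ref{lem:exit}(c), Lemma \ref{lem:fast} and \eqref{burgers}, each curve $y\mapsto(y,u(t_0,y,z))$ satisfies the hypotheses of Lemma \ref{lem:steady} with $B=t_0^C$. If $\kappa$ is small, that lemma shows that $\hat\rho(t',k)$ varies by $O(Rt^{-m})$ over $t'\ge t$. This proves \eqref{mix}.

Derivatives of the datum in $z$ entered this argument only through (i), so the first assertion of (iv) follows too. Using test functions that also depend on $v$ proves the weak convergence of $f$.

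Apart from the contribution of $c_*\chi(H/3)$, the limiting density is
\[
\int_0^\infty\frac{d\varpi(e)}{P(\sqrt{2e})\sqrt{2(e-U(x))}},
\]
where $P$ is the period and the signed measure $\varpi$ is the distribution of the final energy. By Lemma \ref{lem:exit}(c), a final energy below a small number $e_0$ requires $t_e\gtrsim\log^2e_0$. So \eqref{measure} gives $|\varpi|([0,e_0])\lesssim_mV^2\|f\|_\infty e_0^m$ for all $m$. Differentiating under the integral sign gives the bound on $\mathsf N$. Its constants involve $U$ only through $\|U\|_{C^3}$. \qed

\section{The approximate solution}\label{sec:echo}
In this section we prove Proposition \ref{prop:base}. The large parameter is $1/\delta$, and $M$ is a large integer that depends on the prescribed accuracy. We use the units \eqref{scale} with $\lambda=T$. In these units the wave is $V^{-2}A_0(t/V)U$. It vanishes for $t\le1/\delta$, and its $m$th time derivative is $O(\delta^{2+m})$. The time $t_{in}$ becomes $1/T$.

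Let $\mathsf a$ and $\mathsf b$ be smooth $2\pi$-periodic functions. We require $\mathsf a=0$ on $[-1,1]$ and $\mathsf a=1$ on $[\pi-2,\pi+2]$. The function $\mathsf b$ has mean one and is supported in $[\pi-1,\pi+1]$ modulo $2\pi$. The datum at time $0$ is
\begin{equation}\label{datum}
\mu_b(v)+2L^3\,\mathsf a(x/\delta)\,\chi(v/T)\cos(Lx).
\end{equation}
We call the second term the \emph{amplifier}. It vanishes for $|x-\pi|\le\delta$.

Put $K_1=(TV)^{20}$. The function $\mu_b$ is $T\mu(v/T)$ plus a small positive term that ensures (C2). In the units of \S\ref{sec:outline}, this term is $2K_1^{-p/8}\chi_1(v/K_1^{C_2/2})$, where $\chi_1\ge0$ equals $1$ on $[-3,3]$ and is supported in $[-4,4]$. Thus $\mu_b$ is constant for $|v|\le3T$, where it dominates the amplifier.

\subsection{The response of nonresonant particles}
Given a potential that vanishes near $t=0$, define mean-zero functions $u_j(t,x)$ by
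\begin{equation}\label{uj}
u_1=-(\phi-\bar\phi),\qquad\p_xu_{j+1}=-\p_tu_j-\tfrac12\p_x\sum_{i+i'=j}u_iu_{i'}.
\end{equation}
Then $u=J+\sum_{j\le M}u_jJ^{-j}$ solves $\p_tu+u\p_xu=E$ up to terms of order $J^{-M}$. Our potentials will be $L^2$-smooth of size at most $L^2$, so the residual is negligible for $|J|\ge T$. The formula $f(t,x,u(t,x,J))=\mu_b(J)$ therefore describes the evolution of $\mu_b$ up to a negligible error. This remains true for times up to any fixed power of $1/\delta$. The density is $-\int\mu_b'(J)u\,dJ$, which is a constant plus
\begin{equation}\label{bulk}
\cB=\sum_{j\le M}m_j[\mu_b]\,u_j,\qquad m_j[F]:=-\int F'(J)J^{-j}dJ.
\end{equation}
Note that $m_j[\mu_b]=O(T^{1-j})$.

We will use the amplifier to create a layer $F(v)$, at velocities of order one, such that
\begin{equation}\label{tune}
m_1[\mu_b+F]=-\zeta D,\qquad m_j[\mu_b+F]=0\quad(2\le j\le M).
\end{equation}
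After that, any weak and slowly varying potential induces the charge $\zeta(\rho-\bar\rho)=D(\phi-\bar\phi)$. When $D=1$, the amplitude of the mode $\cos x$ can therefore be prescribed freely.

\subsection{The echo chain}
Put $s=Lt$ and $E=L\sE(s,x)$, and write the amplifier as $L^3g(s,x-tv,v)$. Ignoring spatial means in the Poisson equation, we must solve
\begin{equation}\label{profile}
\p_sg+\sE\Big(s,z+\frac{sv}L\Big)\Big(\p_v-\frac sL\p_z\Big)g=0,\qquad\p_x\sE=\zeta\big(L^2\rho[g]+L^{-1}\cB\big).
\end{equation}
We look for finite real sums $\sE=\sum\sE_j(s,x)e^{ijLx}$ and $g=\sum g_j(s,z,v)e^{ijLz}$ with $2\pi\delta$-periodic coefficients. The harmonics of the density are
\[
\rho_j(s,x)=\int g_j(s,x-sv/L,v)e^{-ijsv}dv.
\]

\begin{lemma}\label{lem:echo}
Let $F_0\in C_c^\infty(1,2)$ satisfy $\int F_0v^idv=0$ for $0\le i<M$, and put $q_0=F_0(v)\mathsf b(z/\delta)$. If $L$ is a sufficiently high power of $s_*$, there is a field on $0\le s\le s_*$ with the following properties.
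\begin{itemize}
\item[(a)] It is supported in $s\gtrsim\delta$. We have $\sE_0=O(L^{-1/2})$. For $j\ne0$, $\sE_j=O(L^{-3})$, and $\sE_j$ vanishes for $s\ge s_*/2$.
\item[(b)] The Poisson equation holds for $t\ge1/T$, up to a negligible error.
\item[(c)] Up to a negligible error, $L^3g=q+L^3\sum_{j\ne0}g_je^{ijLz}$ at $s=s_*/2$. The $g_j$ are $\delta^{-1}$-smooth of size one, and they vanish on $\{|z-\pi|\le\delta,\ |v|\le3\}$. The function $q$ is supported in $1/2\le|v|\le2\delta^{-2}$. The difference $q-q_0$ is $O(L^{-1/3})$, and remains so under repeated application of $\delta\p_z$, $\p_v$ and $v\p_v$.
\end{itemize}
\end{lemma}
\begin{proof}
Before the field starts, the amplifier moves freely. Its density is negligible for $t\ge1/T$, because each integration by parts in $v$ gains $(L\delta)^{-1}$. For $s\gtrsim\delta$ we split the datum with the cutoff $\chi(\delta^2v)$ into an inner and an outer part. Below, the losses $\delta^{-C}$ include powers of $s_*$, but they do not depend on $L$.

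\emph{Function classes.} A coefficient $\sE_j$ is \emph{regular} if it keeps its size under repeated application of $\delta\p_x$ and $s\p_s$, and is supported in $s\gtrsim\delta$. For $j\ne0$ we also require rapid decay in $s$, and support in $|x/\delta-\pi|\le3/2$ modulo $2\pi$. We measure fields by
\[
\|\sE\|=L^3\max_{j\ne0}\operatorname{size}(\sE_j)+L^{1/2}\operatorname{size}(\sE_0),
\]
and we work with $\|\sE\|\lesssim1$. A coefficient $g_j$ is regular if it keeps its size under $\delta\p_z$, $\p_v$ and $s\p_s-v\p_v$.

\emph{The inner part.} We expand the solution of the transport equation in a truncated Duhamel series. Each step preserves regularity and the support in $(z,v)$. Indeed, $s\p_s-v\p_v$ annihilates $sv$, and the factors $js$ produced by $\p_v$ are absorbed by the decay of $\sE_j$. Each step multiplies the size by $\delta^{-C}\operatorname{size}(\sE_j)$.

For $j\ne0$, integration by parts in $v$ shows that $\rho_j$ decays rapidly in $s$. Terms of the series that contain no $\sE_j$ with $j\ne0$ belong to the harmonics $\pm1$. On these terms $\p_v$ gains $\delta^2$, so their density is negligible for $s\gtrsim\delta$. All other terms are supported within $\delta^{-C}/L$ of the spatial support of the $\sE_j$, $j\ne0$. There $\mathsf a=1$.

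Consider the terms that are linear in the $\sE_j$, $j\ne0$. We may omit the shifts $sv/L$ in the slowly varying coefficients, at a relative cost $\delta^{-C}/L$. For $j\ge1$, the interaction of $\sE_{j+1}$ with $e^{-iLz}$ then contributes
\[
-\int_0^s\!\!\int\sE_{j+1}(s',x)\,e^{iv((j+1)s'-js)}\,(\p_v+is')\chi(\delta^2v)\,dv\,ds'
\]
to $\rho_j$. The field varies on time scales $\gtrsim\delta$, and $\chi=1$ near $0$. So $\chi$ can be replaced by $1$ at negligible cost, and the integral in $v$ selects the time $s'=js/(j+1)$. This is the echo. The interaction of $\sE_{j-1}$ with $e^{iLz}$ is negligible, because $|(j-1)s'-js|\ge s\gtrsim\delta$. Computing $g_0$ in the same way, we obtain
\begin{align}
\rho_j(s)&=-\frac{2\pi i}{j+1}\,s'\sE_{j+1}(s')\Big|_{s'=js/(j+1)}+\cR_j(s)\qquad(j\ge1),\label{rhoj}\\
g_0(s_*/2)&=2\operatorname{Re}\int_0^\infty-is\,\sE_1(s,z)e^{isv}ds+\cR_0.\label{g0}
\end{align}
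The remainders are regular, and they are polynomial in $\sE$. The size and the Lipschitz constant of each $L^3\cR_j$ are $O(\delta^{-C}L^{-1/2})$.

Fix a linear operator $\Pi$ of the following form. The function $\Pi h$ is $\chi(2v)h$ plus a combination of fixed functions supported in $1<v<2$, chosen so that the first $M$ moments of $\Pi h$ vanish. Let a hat denote the transform $\int e^{-isv}(\cdot)dv$. We solve the system
\begin{align*}
\sE_1&=\frac i{2\pi s}\big(L^{-3}q_0-\Pi\cR_0\big)^\wedge,\\
\frac{2\pi i}{j+1}\,s\,\sE_{j+1}(s)&=\big[\cR_j-\zeta L^{-2}(ijL+\p_x)\sE_j+L^{-3}\cB_j\big]\Big(\frac{j+1}js\Big)\qquad(j\ge1),\\
\sE_0&=\zeta\p_x^{-1}\big(L^2\rho_0+L^{-1}\cB_0\big).
\end{align*}
By \eqref{rhoj}, the last two lines are the Poisson equation. The second line says that the charge of each pulse is supplied by the echo of an earlier and weaker pulse.

We cut off the first line to $s\ge\delta$, which costs $O(\delta^M)$ because of the vanishing moments. We cut off the first two lines to $s\le s_*/2$, at negligible cost. In $\cB$ we expand $\p_x^{-1}$ on nonzero harmonics in powers of $\p_x/L$, so that it preserves supports.

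This system has Lipschitz constant $O(\delta^2)$ for $\|\cdot\|$. Indeed, the term $m_1u_1$ of $\cB$ contributes $\zeta m_1\p_x^{-2}\sE_0$ to the last line, and $\p_x^{-1}$ gains $\delta$ by periodicity. The terms $m_ju_j$ with $j\ge2$ are much smaller, since each time derivative costs $L/\delta$ and comes with a factor $1/T$. Every other term gains $\delta^{-C}L^{-1/2}$.

We can therefore solve the system by iteration. Each step at worst halves the lower end of the time support and enlarges the spatial support by $\delta^{-C}/L$, so the iterates stay regular. By \eqref{g0}, $L^3g_0=q_0+L^3(1-\Pi)\cR_0$ up to a negligible error. This function vanishes for $|v|\le1/2$, and we take it as $q$.

\emph{The outer part.} On $|v|\ge\delta^{-2}$ we seek the distribution as $L^3e^{iLx-isv}\sum_jb_j(s,x,v)e^{ijLx}$ plus its conjugate. The equations are
\[
\Big(\p_s+\frac vL\p_x+ijv\Big)b_j=-\sum_l\sE_l\,(\p_v-is)b_{j-l}.
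\]
We use the class in which $\p_s$, $\p_x$ and $\p_v$ cost $\delta|v|$, $\delta^{-1}$ and $\delta^2$ respectively. For $j\ne0$ we invert the left side by a Neumann series around $ijv$, which gains $\delta$ at each term. For $j=0$ we integrate along characteristics. Both operations preserve the class, and the right side gains $\delta^{-C}L^{-1/2}$, so we can solve by iteration.

Since $s\gtrsim\delta$, integration by parts against $e^{-isv}$ shows that the density of the outer part is negligible. The inversion for $j\ne0$ is local in $s$, so only $b_0$ remains at $s=s_*/2$. This completes the proof of (b) and (c).
\end{proof}

\subsection{Tuning the layer}
After $s=s_*/2$ we keep only the field generated by $q$ and by $\cB$. We will check in \S\ref{sec:later} that the harmonics $j\ne0$ carry negligible charge. In the variables $x'=x/\delta$, $s'=t/\delta$ and $\sE'=\delta E$, the equations are
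\[
\p_{s'}q+\sE'(s',z'+s'v)(\p_v-s'\p_{z'})q=0,\qquad\sE'=\mathcal P[\sE']:=\zeta\delta^2\p_{x'}^{-1}\big(\rho[q]+\cB\big).
\]
We use fields that decay rapidly in $s'$ and keep their size under $\p_{x'}$ and $s'\p_{s'}$. As above, the Duhamel series preserves regularity of $q$. This time there is no loss, because the field decays. The nonzero modes of $\rho[q]$ decay rapidly in $s'$. So $\mathcal P$ has size and Lipschitz constant $O(\delta^2)$.

To join this field to the previous one, let $\psi(s/s_*)$ increase from $0$ to $1$ on $[s_*/2,s_*]$. We solve $\sE'=(1-\psi)\delta L\sE_0+\psi\mathcal P[\sE']$ by iteration. On the overlap, $\delta L\sE_0$ is already a fixed point of the causal contraction $\mathcal P$, up to a negligible error. Hence $\sE'-\mathcal P[\sE']$ is negligible everywhere.

We cut off $\sE'$ before $s'=\delta^{-1/2}$, that is, before $t=\delta^{1/2}$. This completes the definition of $\phi^e$. Condition (A1) follows from Lemma \ref{lem:echo}(a), from $\sE'=O(\delta^2)$, and from the regularity of these fields.

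The final profile $q_\infty$ is $2\pi\delta$-periodic in $z$. It is uniformly smooth in $(z/\delta,v)$ and is supported in $|v|\ge1/2$. Its mean $F$ satisfies $m_j[F]=m_j[F_0]+O(\delta^2)$.

Integer powers of $v$ are linearly independent on $(1,2)$. So we can let $F_0$ range over an $M$-dimensional space of admissible functions on which $(m_1,\dots,m_M)$ is an isomorphism. The correction $O(\delta^2)$ is polynomial in $F_0$, and it is small in $C^1$ on bounded sets. We can therefore solve \eqref{tune}, with $F_0$ bounded and continuous in $D$.

\subsection{Later times}\label{sec:later}
\emph{The harmonics $j\ne0$.} Let $t_a=s_*/(2L)$. After $t_a$ these harmonics move as if they had started from $g_je^{ijLz}$ at time $0$ in the potential $\mathbf 1_{t\ge t_a}\phi$. After rescaling, this potential satisfies the hypotheses of Proposition \ref{prop:mix}(iv) at a level $K=\delta^{-C}$. The exponent does not depend on $s_*$ or $L$.

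For $t_a\le t\le Vt_2$, Lemma \ref{lem:compress} and (F2) show that $\p_zX$ and $t^{-1}\p_vX$ are $\delta^{-C}$-smooth of size $\delta^{-C}$, and that $\p_vX\ge\delta^Ct$. Consider
\[
\iint g_j\,e^{i(jLz-kX)}dz\,dv.
\]
If $|k|\le L\delta^{C+1}$, each integration by parts in $z$ gains $\delta^{-C'}/L$. Otherwise $|k|t\gtrsim s_*\delta^{C+1}$, and each integration by parts in $v$ gains $\delta^{-C'}/s_*$. We now fix $s_*=\delta^{-C'-1}$, so that the integral is negligible.

For later times we use the two estimates of Proposition \ref{prop:mix}(iv). The second makes the density negligible up to time $L^c$, for a small absolute $c$. The first does so from then on, provided $L^c\ge K^{C_0}$. We fix $L$ so that this condition and the one in Lemma \ref{lem:echo} hold.

\emph{The layer.} For $t\ge\delta^{1/2}$ only the wave is present. For the wave, \eqref{uj} gives $u_j=O(\delta^{j+1})$, so the expansion is valid for all $|J|\ge1/2$. Let $h_j(t)$ be the mean of $\frac12\sum_{i+i'=j}u_iu_{i'}$, and put
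\[
\Theta=Jx-\frac{tJ^2}2+\sum_{j\le M}\Big(\p_x^{-1}u_j-\int_0^th_j\,dt'\Big)J^{-j}.
\]
Then $\p_t\Theta+\frac12(\p_x\Theta)^2+\phi-\bar\phi$ is negligible. Consequently $J$ and $\p_J\Theta$ are conserved up to negligible errors, where $v=\p_x\Theta=u$. They equal $v$ and $x-tv$ before the wave starts. The density of the layer is therefore
\[
\int q_\infty(\p_J\Theta,J)\,\p_Ju\,dJ.
\]
A nonzero spatial mode of $q_\infty$ has frequency $|l|\ge1/\delta$, so $|l|t\ge\delta^{-1/2}$. Since $\p_J^2\Theta=-t(1+O(\delta))$ together with its $J$-derivatives, such modes contribute negligibly. The mean contributes a constant plus $\sum_jm_j[F]u_j$. Adding \eqref{bulk} and using \eqref{tune}, we find that $\zeta(\rho-\bar\rho)-D(\phi-\bar\phi)$ is negligible.

\emph{Conclusion.} We return to the units of \S\ref{sec:outline}. By (F3), we have shown that
\[
-\p_x^2\phi-\zeta(\rho-\bar\rho)-A_0S_0
\]
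is negligible for $t_{in}\le t\le K_1^{C_0}$. By \eqref{mix}, $S-S_0$ is negligible, and so is $\sigma$ for all $t\ge t_{in}$.

Finally we add the term $d=\chi_0K_1^{-p-C_4}e^{-t/K_1}$ required by (C1). By Proposition \ref{prop:mix}(i) and (F3), it changes $\sigma$ and $S$ by $O(K_1^{-p-1})$ if $C_4$ is large. Condition (A4) holds with $\Psi=\mathrm{id}$ and $r=0$. The remaining conditions follow from \eqref{datum}. This proves Proposition \ref{prop:base}. \qed

\section{Correction by fast beams}\label{sec:beams}
In this section we prove Proposition \ref{prop:step}. The large parameter is $K$, and $E=-\p_x\phi$ is the field of the given configuration.

\subsection{Scales}
Put $\tau=K^{C_0}$ and $\tau_0=K\tau$. By \eqref{mix}, $\sigma$ is negligible for $t\ge\tau$. By Proposition \ref{prop:mix}, (C2), (C3) and (F1), there is $B=K^{C_1}\ge\tau_0$ such that on $[0,\tau_0]$:
\begin{itemize}
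\item the moments $\int v^if\,dv$ are $B$-smooth of size $B^C\Lambda^{i/2}$;
\item the error $\sigma$ is $B$-smooth, and for $t\ge t_{in}$ it has size $K^{-p}B^C$.
\end{itemize}
It is important that $C_1$ does not depend on $C_2$. This holds because $R$ enters Proposition \ref{prop:mix} only through the sizes.

By Taylor's formula, $\sigma$ is equally small on $[t_{in}-(BK)^{-1},t_{in}]$. We cut it off there and on $[\tau,2\tau]$, and we replace $B$ by $BK$. This gives a $B$-smooth function $\tilde\sigma$ of size $K^{-p}B^C$, supported in $0\le t\le2\tau$. The difference $\sigma-\tilde\sigma$ is negligible for $t\ge t_{in}$.

Let $\tau_1$ be a sufficiently high power of $B$. We fix $C_2$ so that all the powers $B^C$ and $\tau_1^C$ below are at most $\Lambda^{1/4}$. Put
\[
\alpha^2=K^{-p}\Lambda,\qquad\epsilon(t)=\alpha e^{-t/\tau}.
\]
The exponents $C_3$, $C_4$ and $p_0$ are fixed afterwards, in that order. In particular, $\alpha$ is smaller than any of the fixed negative powers of $K'$ that we need.

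We treat $\theta=\Lambda t$ as an independent periodic variable, and $\jap\cdot_\theta$ denotes the mean over $\theta$. A function is \emph{slow} if it does not depend on $\theta$, and \emph{oscillating} if this mean vanishes. An expression has \emph{degree} $n$ if it equals $\epsilon^n$ times a trigonometric polynomial in $\theta$ whose coefficients are $B$-smooth on $[-1,\tau_0]\times\T$.

We will add to $\phi$ the potential $\phi^+=\phi_1+\phi_2+\cdots$. Here $\phi_n$ has degree $n$ and is slow for $n\ge2$. The first term is
\begin{equation}\label{carrier}
\phi_1=\Lambda\epsilon\psi,\qquad\p_x^2\psi=\operatorname{Re}\big[(1+w(t,x))e^{i(x+\theta)}\big],\qquad\bar\psi=0.
\end{equation}
The unknown $w$ has size at most one and has only positive frequencies in $x$. Every object in the next two subsections is polynomial in $w$ and its conjugate. The stated bounds hold for each multilinear term, so they are also Lipschitz bounds.

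\subsection{The particles already present}
We choose $\phi_2,\phi_3,\dots$ so that the new flow is conjugate to the old one. We work with polynomials in $v$, and in measuring sizes we count $v$ as $\Lambda^{1/2}$. Let
\[
\cD=\Lambda\p_\theta+\p_t+v\p_x+E\p_v.
\]

\begin{lemma}\label{lem:hom}
Let $G$ be a polynomial in $v$ whose coefficients have degree $n\ge1$, and suppose it has size $\epsilon^n$. There are a polynomial $\Gamma$ and a slow function $\varphi(t,x)$ of the same degree such that $\cD\Gamma-G-\varphi$ is negligible. They depend linearly on $G$, and
\[
\Gamma=O(B^C\epsilon^n),\qquad\varphi=-\jap G_\theta\big|_{v=0}+O(B^C\Lambda^{-1/2}\epsilon^n).
\]
If $G$ is oscillating, then so is $\Gamma$, and $\varphi=0$.
\end{lemma}
\begin{proof}
To the oscillating part of $G$ we apply $\Lambda^{-1}\p_\theta^{-1}$. To a slow monomial $a(t,x)v^i$ with $i\ge1$ we assign
\[
(\p_x^{-1}a)\,v^{i-1}-\Big(\int_t^{\tau_0}\bar a\,dt'\Big)v^i.
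\]
The time integral preserves the degree and costs a factor $\tau$. The slow monomial with $i=0$ is canceled by $\varphi$. The residual is smaller than $G$ by a factor $B^C\Lambda^{-1/2}$, and we iterate.
\end{proof}

Let $\Psi^+$ be the time-one Hamiltonian flow of $\Gamma=\Gamma_1+\Gamma_2+\cdots$, and write $\operatorname{ad}G=\{G,\Gamma\}=\p_xG\,\p_v\Gamma-\p_vG\,\p_x\Gamma$. The change of variables $\Psi^+$ turns the Hamiltonian $v^2/2+\phi+\phi^+$ into
\begin{equation}\label{lie}
\frac{v^2}2+\phi+\phi^++\sum_{m\ge1}\frac1{m!}\operatorname{ad}^{m-1}\big(\{\phi^+,\Gamma\}-\cD\Gamma\big).
\end{equation}
We use Lemma \ref{lem:hom}, one degree at a time, to make this equal to $v^2/2+\phi$. Terms of degree $n$ are $O((\Lambda^C\epsilon)^n)$, so we may stop at a finite degree with a negligible remainder. The first two equations are
\[
\cD\Gamma_1=\phi_1,\qquad\cD\Gamma_2=\phi_2+\tfrac12\{\phi_1,\Gamma_1\}.
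\]
Expanding $\cD^{-1}$ around $(\Lambda\p_\theta)^{-1}$ gives $\p_v\Gamma_1=\Lambda^{-1}\epsilon\,\p_x\psi+O(B^C\Lambda^{-3/2}\epsilon)$. Hence
\begin{equation}\label{pond}
\phi_2=-\tfrac12\epsilon^2\jap{\psi_x^2}_\theta+O(B^C\Lambda^{-1/2}\epsilon^2).
\end{equation}
This cancels the usual ponderomotive potential.

For $t\ge0$ the old particles will be described by $f^{old}=f\circ(\Psi^+)^{-1}$. Put $Y=x\circ\Psi^+-x=\p_v\Gamma+\cdots$. Taylor expansion of $e^{-ik(x+Y)}$ gives
\begin{equation}\label{old}
\rho^{old}=\rho+\sum_{m\ge1}\frac{(-\p_x)^m}{m!}\int Y^mf\,dv.
\end{equation}
A finite sum is accurate up to a negligible error for frequencies $|k|\le\alpha^{-1/2}$. From now on $\rho^{old}$ denotes this finite sum. By the bounds on the moments, the term of degree one is oscillating and is $O(B^C\epsilon)$. The slow part of $\rho^{old}-\rho$ is $O(B^C\Lambda^{-1/2}\epsilon^2)$.

\subsection{The charge of the beams}
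The new particles will have a distribution $h$ supported in $|v|\gtrsim\Lambda^{1/2}$. Let $E^+=-\p_x\phi^+$. The negative moments $M_i=\int hv^{-i}dv$ must satisfy
\begin{equation}\label{moments}
(\Lambda\p_\theta+\p_t)M_{i+1}+\p_xM_i+(i+1)(E+E^+)M_{i+2}=0\qquad(i\ge0).
\end{equation}
We first solve these equations for $i\le i_*$, where $i_*$ is large, with $M_{i_*+2}=0$. The spatial mean of $M_0$ plays no role. The oscillating part of the Poisson equation prescribes
\begin{equation}\label{osc}
M_0^{osc}=-\zeta\p_x^2\phi_1-(\rho^{old})^{osc}.
\end{equation}
The unknowns are $\jap{M_0}_\theta$ and the $M_i$ with $i\ge1$.

In each degree, \eqref{moments} is a linear system whose coefficients involve only $E$. Its right sides $G_i$ are known from \eqref{osc} and from lower degrees. We measure them by $\max_i\Lambda^{i/2}\operatorname{size}(G_i)$. An approximate solution is obtained as follows.
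\begin{itemize}
\item The oscillating part of $G_i$ contributes $\Lambda^{-1}\p_\theta^{-1}G_i^{osc}$ to $M_{i+1}$.
\item The nonzero spatial modes of the slow part contribute $\p_x^{-1}\jap{G_i}_\theta$ to $M_i$.
\item The mean over $x$ and $\theta$ contributes $-\int_t^{\tau_0}\jap{\bar G_i}_\theta\,dt'$ to $M_{i+1}$.
\end{itemize}
In each case the residual is smaller by a factor $B^C\Lambda^{-1/2}$. So we can solve by iteration.

In degree one everything oscillates, and only the first rule is used. It gives $M_i=O(\Lambda\epsilon B^C(B^C/\Lambda)^i)$ and
\[
\zeta M_2=\Lambda^{-1}\epsilon\,\p_x^4\psi+O(B^C\Lambda^{-2}\epsilon).
\]
The right sides in degree two therefore have size $B^C\epsilon^2$. The equation with $i=0$ gives
\begin{equation}\label{slowcharge}
\zeta\p_x\jap{M_0}_\theta=\epsilon^2\jap{\psi_x\psi_{xxxx}}_\theta+O(B^C\Lambda^{-1/2}\epsilon^2).
\end{equation}

It remains to satisfy the slow part of the Poisson equation, which is
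\[
\tilde\sigma-\p_x^2\jap{\phi^+}_\theta-\zeta\jap{\rho^{old}-\rho}_\theta-\zeta\jap{M_0}_\theta=0
\]
modulo functions of $t$. We have $\psi_x\psi_{xxxx}=\p_x(\psi_x\psi_{xxx}-\frac12\psi_{xx}^2)$. So the leading terms from \eqref{pond} and \eqref{slowcharge} add up to
\[
\epsilon^2\jap{\psi_x\psi_{xxx}+\psi_{xx}^2}_\theta-\epsilon^2\jap{\psi_x\psi_{xxx}-\tfrac12\psi_{xx}^2}_\theta=\tfrac32\epsilon^2\jap{\psi_{xx}^2}_\theta=\tfrac34\epsilon^2|1+w|^2.
\]
Let $P_+$ be the projection onto positive frequencies, which costs at most a factor $B$ in size. The equation becomes
\[
w=-P_+\Big(\frac{4\tilde\sigma}{3\epsilon^2}+|w|^2+\cR[w]\Big),
\]
where $\cR$ has size and Lipschitz constant $O(B^C\Lambda^{-1/2})$. Since $\tilde\sigma$ is supported in $t\le2\tau$, the term $\tilde\sigma/\epsilon^2$ has size $B^C/\Lambda$. We solve for $w$ by iteration.

We now introduce cutoffs. First we multiply $\phi^+$ and the right side of \eqref{osc} by $\chi_0(t)$, and we solve \eqref{moments} again. The three rules are local in time or integrate from the future, so nothing changes for $t\ge0$. Near $t=-1$ the $M_i$ with $i\ge1$ are constants of size $O(\alpha\Lambda^{-i/2})$.

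Next we multiply $\phi^+$, $\Gamma$ and the $M_i$ by $\chi(2t/\tau_0)$. This has negligible cost, since $\epsilon(\tau_0/2)\le e^{-K/2}$. Finally we multiply $\Gamma$ by $\chi(v/(10\Lambda^{1/2}))$, which does not affect the old particles.

\subsection{Construction of the beams}
Let $\Lambda'=(K')^{C_2}$. To keep the distribution positive we need a small homogeneous population underneath the beams. Let $\kappa(v)\ge0$ be an even function built from fixed cutoffs. It equals $K^{-p/4}$ for $2\Lambda^{1/2}\le|v|\le3(\Lambda')^{1/2}$ and is supported in $\Lambda^{1/2}\le|v|\le4(\Lambda')^{1/2}$.

Choose a combination $\kappa_1$ of fixed bumps, rescaled to $[\Lambda^{1/2},2\Lambda^{1/2}]$, such that
\begin{equation}\label{init}
\int(\kappa+\kappa_1)v^{-i}dv=M_i(-1)\qquad(1\le i\le i_*+1).
\end{equation}
Since $\kappa$ is even, $\kappa_1=O(K^{-p/4})$.

\begin{lemma}\label{lem:beam}
There is a $B^C$-smooth function $b(x,v)$ of size $\alpha\Lambda^C$, supported in $\Lambda^{2/3}\le|v|\le\Lambda^2$, with the following property. Let $h$ solve the Vlasov equation with potential $\phi+\phi^+$ and datum $h(-1)=\kappa+\kappa_1+b$. Then the nonzero Fourier coefficients of $\int h\,dv-M_0(t,x,\Lambda t)$ are negligible, uniformly for $t\ge-1$.
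\end{lemma}
\begin{proof}
\emph{The oscillating density.} We work on $|t|\le\tau_1$, with the fields extended by zero, and we keep $\theta$ as an independent variable. In the coordinate $J=\operatorname{sgn}(v)\sqrt{v^2+2\phi}$ the equation is
\begin{equation}\label{beam}
\cT h=(J-v)\p_xh-\frac{\p_t\phi+vE^+}J\,\p_Jh,\qquad\cT=\Lambda\p_\theta+\p_t+J\p_x.
\end{equation}
The density is $\int h\,(J/v)\,dJ$. For $|J|\ge\Lambda^{1/2}$, the coefficients on the right and the function $J/v-1$ are $O(B^C\Lambda^{-1/2})$.

Put $Z=\Lambda^{-1}J\p_J-t\p_\theta$. We use the class of functions supported in $|J|\ge\Lambda^{1/2}$ that keep their size in $L^\infty_tL^1_{x,J,\theta}$ under repeated application of
\[
\p_\theta,\qquad B^{-1}\p_t,\qquad B^{-1}\p_x,\qquad B^{-1}Z,\qquad(B\tau_1)^{-1}\p_J.
\]
Multiplication by the coefficients of \eqref{beam} preserves this class, because $E^+$ is supported in $t\le\tau_0\le B$. The only nonzero commutators with $\cT$ are $[\cT,Z]=\Lambda^{-1}(\p_t-\cT)$ and $[\cT,\p_J]=-\p_x$. So the forward inverse $\cT^{-1}$, applied to sources that vanish for $t\le-3/4$, preserves the class and costs a factor $\tau_1$.

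The identity $t\p_\theta\int h\,dJ=-\int(Z+\Lambda^{-1})h\,dJ$ can be applied repeatedly. It shows that the oscillating density of a member of the class is $B$-smooth and decays rapidly in $t/B$.

Conversely, let $r=\sum_{n,l\ne0}r_{nl}(t)e^{i(n\theta+lx)}$ be such a density. We cut it off to $|t|<\tau_1$ at negligible cost. With a hat denoting the Fourier transform in time, put
\[
h_r=\sum_{n,l\ne0}\frac{|l|}{2\pi}\,\hat r_{nl}(-n\Lambda-lJ)\,e^{i(n\theta+lx)-i(n\Lambda+lJ)t}.
\]
Then $\cT h_r=0$ and $\int h_r\,dJ=r$. The summands decay rapidly in $l/B$ and in $(n\Lambda+lJ)/B$. So we may cut $h_r$ off to $\Lambda^{2/3}\le|J|\le\Lambda^2$ at negligible cost. Direct differentiation shows that $h_r$ belongs to the class, with a loss of $B^C$ in size.

We now write $h$ as $\kappa+\kappa_1+h_r$ plus $\cT^{-1}$ applied to the right side of \eqref{beam}. We require the nonzero spatial modes of its oscillating density to equal those of $M_0^{osc}$. This is a linear system for $(h,r)$ that gains $\tau_1^C\Lambda^{-1/2}$, and we solve it by iteration. Every oscillating term contains $E^+$ or $M_0^{osc}$, so $r=O(\alpha\Lambda^C)$. Let $b$ be the value of $h_r$ at $t=-1$, $\theta=-\Lambda$. By (F3), the exact solution differs negligibly from the one just constructed on $[-1,\tau_1]$.

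\emph{The slow density.} Let $m_i=\int hv^{-i}dv-M_i$, where $h$ is the constructed solution and $m_0$ is taken modulo its spatial mean. These functions are $B$-smooth of size $\Lambda^{C-i/2}$. They solve \eqref{moments} up to negligible errors. The oscillating part of $m_0$ is negligible. By \eqref{init}, the mean of each $m_i$ over $x$ and $\theta$ vanishes at $t=-1$.

Put $\mathcal M_j=\max_{i\le j}\Lambda^{i/2}\operatorname{size}(m_i)$. We estimate each component from \eqref{moments} as in the three rules above, now integrating the means forward from $t=-1$. This gives $\mathcal M_j\lesssim\Lambda^{-1/4}\mathcal M_{j+2}$ for $j<i_*$, up to a negligible error. If $i_*$ is large, $m_0$ is therefore negligible on $[-1,\tau_1]$.

\emph{Large times.} By Lemma \ref{lem:fast} and (F2), the exact solution at time $\tau_0$ is $B^C$-smooth in $(x,v)$. After $\tau_0$ the potential is $A(t)U$. Replacing it by $U$ changes $h$ negligibly in $L^1$, uniformly in time. We apply Lemma \ref{lem:steady} to vertical segments. If $\tau_1$ is a sufficiently high power of $B$, the density varies negligibly over $t\ge\tau_1$. Since $M_0=0$ for $t\ge\tau_0$, the lemma follows.
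\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Transport $f^{old}(0)$ back to $t=-1$ with the potential $\phi+\phi^+$. The result is $f(-1)$ composed with a map that is $O(\alpha\Lambda^C)$-close to the identity. The functions $\phi^+(t,x,\Lambda t)$ and
\[
f^{old}(-1)-f(-1)+\kappa_1+b
\]
are $\Lambda^C$-smooth of size $K^{-p/4}$. We fix $C_3$ larger than this exponent and larger than $2$.

The implicit constants in these bounds depend on $p$. To restore the constants $\mathfrak c_m$, we mollify both functions at scale $1/K'$. As kernel we use a finite combination of integer dilates of a fixed bump, with enough vanishing moments to make the change negligible. Derivatives of order $m$ of the mollified functions are bounded by $C(p)C_mK^{-p/4}(K')^m$, where $C_m$ is absolute.

Define $f'(-1)$ by adding $\kappa$ and the second mollified function to $f(-1)$. Define $\phi'$ by adding to $\phi$ the mollified $\phi^+$ and the term $d^+(t)U$, where
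\[
d^+(t)=\chi_0(t)(K')^{-p'-C_4}e^{-t/K'}.
\]
For large $K$ this gives \eqref{incr}, (A2) and (C1). It also gives (A3), with a loss of margin of at most $1/K$. The set on which $f'(0)$ is constant shrinks by less than $1/K$.

\emph{Positivity.} For $|v|\le3\Lambda^{1/2}$, the old datum is at least $K^{-p/8}$, which dominates all the changes. For larger $|v|$, the mollified increment is $O(\alpha\Lambda^C)$ and is supported where $\kappa=K^{-p/4}$. This gives (C2). The new datum is independent of $x$ for $|v|\ge K'$.

\emph{Condition (A4).} We use $\Psi'=\Psi^+\circ\Psi$, which is the identity for $t\ge\tau_0$. By \eqref{lie}, the new remainder is the old one plus two terms.

The first term is negligible and is supported in $t\le\tau_0+1$. It is therefore at most $K^{-2}\ddot d^+$.

The second term is $d^+(t)$ times the change of the vector field $(0,-U')$ under $\Psi'$. For $t\ge K$ we have $\Psi=\mathrm{id}$, so this term is $O(\alpha\Lambda^Cd^+)$, which is at most $K^{-2}\ddot d^+$. For $t\le K$ it is $O((K')^{-p'-C_4})$. This is at most $K^{-2}\ddot A$, because (C1) gives $\ddot A\gtrsim K^{-p-C_4-2}$ there.

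Hence (A4) holds with $A+d^+$ in place of $A$, and with a loss of margin of at most $1/K$. In particular $\phi'$ is admissible at level $K'$.

\emph{The new error.} For $t\ge0$, the function $f^{old}+h$ solves the Vlasov equation for $\phi'$ up to two residuals. One is caused by a negligible vector field supported in $t\le\tau_0+1$. The other is caused by $d^+U$. Proposition \ref{prop:mix}(i), Lemma \ref{lem:fast} and (F3) give
\[
\sup_{t\ge0}\|f'(t)-f^{old}(t)-h(t)\|_{L^1}\lesssim(K')^{C-p'-C_4}.
\]
We fix $C_4$ so that the right side is at most $(K')^{-p'-1}$, and so that it is as large as \S\ref{sec:later} requires.

For $t\ge\tau_0$ we have $f^{old}=f$. There $\sigma$ is negligible, and so is the charge of $h$, by Lemma \ref{lem:beam}. So the counterterm changes by $O((K')^{-p'-1})$, and (C3) holds for these times.

For $t_{in}\le t\le\tau_0$ and $|k|\le\alpha^{-1/2}$, condition (C3) follows from \eqref{old}, \eqref{osc}, the choice of $w$ and Lemma \ref{lem:beam}. For $|k|>\alpha^{-1/2}$ it follows from Proposition \ref{prop:mix}, applied to $(\phi',f')$. Indeed, the new error is $(K')^C$-smooth on this interval, and $\alpha^{-1/2}\ge(K')^{C+1}$ when $p_0$ is large.

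Every step was a finite composition of operations that are continuous in $C^\infty$, with cutoffs that do not depend on $(U,D)$. The counterterm is continuous by the uniformity in \eqref{mix}. This completes the proof of Proposition \ref{prop:step}, and hence of Theorem \ref{thm}. \qed

\end{document}
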